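\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\hb}{\hat\beta}
\newcommand{\hth}{\hat\theta}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title{Bootstrap Correctness of Every Order in Logistic Regression\\ up to the Existence Threshold of the MLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
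When the number $p$ of covariates is proportional to the sample size $n$, the maximum likelihood estimator (MLE) in logistic regression is inflated, the usual Bootstrap methods fail, and the known corrections are justified to first order only. We show that Bootstrap refinements of every order are available in this regime. The covariates are centered Gaussian with an unknown covariance matrix, and each observation may carry its own unknown scale. For a linear contrast of the regression vector we construct a resized parametric Bootstrap that is second order correct, and whose $k$-th iterate gives confidence bounds with coverage error $O(n^{-(k+1)/2+\epsilon})$ for every $\epsilon>0$. The ratio $p/n$ may be anywhere below the threshold at which the MLE ceases to exist. With equal scales the result is uniform down to fixed $p$. No sparsity and no smoothing noise are needed, and the contrast need not be small. The proof uses no Edgeworth expansion. It shows that the law of the pivot is a smooth function of $n+1$ nuisance parameters, with derivatives controlled in the supremum norm.
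\end{abstract}

\section{Introduction}\label{sec:intro}

Let $(x_1,y_1),\dots,(x_n,y_n)$ be independent, with $x_i\in\R^p$, $y_i\in\{0,1\}$ and
\begin{equation}\label{model}
\PP(y_i=1\mid x_i)=\sigma(x_i'\beta),\qquad \sigma(t)=(1+e^{-t})^{-1}.
\end{equation}
Put $Z_i=(2y_i-1)x_i$ and $\ell(t)=\log(1+e^{-t})$. The MLE $\hb$ minimizes $\sum_i\ell(Z_i't)$ over $t\in\R^p$. We want accurate confidence bounds for $\psi=a'\beta$, where $a\neq0$ is a given vector. A single coefficient is the main example.

The main reason to prefer the Bootstrap to a normal approximation is second order correctness (SOC), that is, an error $o(n^{-1/2})$; see Hall (1992). Das and Das (2020) established SOC in logistic regression with a fixed design and fixed $p$. They used a perturbation Bootstrap, together with the smoothing device of Lahiri (1993) to remove lattice effects. Their simulations show the largest gains when $p/n$ is not small, and they name growing dimension as a direction for further work. Choudhury and Das (2026) proved Bootstrap consistency over convex sets for $p=o(n^{2/5})$ and over balls for $p=o(n^{1/2})$. Horowitz and Rafi (2023) obtained refinements in high dimension for sparse models fitted by penalization.

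The situation changes when $p/n$ does not vanish. For Gaussian covariates, Cand\`es and Sur (2020) found the ratio beyond which the MLE does not exist. Below it, Sur and Cand\`es (2019) and Zhao, Sur and Cand\`es (2022) showed that a small coefficient is estimated with a multiplicative bias and a non-classical variance, and derived its normal limit. Yadlowsky et al.\ (2021) and Bellec (2022) estimated the required adjustments from the data. These are first order results, and the Gaussian formulas are not correct for elliptical covariates (El Karoui (2018), Zhao and Cand\`es (2022)). Louart (2026) proved a nearly $n^{-1/2}$ rate of normal approximation for strongly convex regularized estimators centered at their own unknown mean. Maleki et al.\ (2026) list higher order approximations in high dimension among the open problems of the area.

Standard resampling is unreliable in this regime (El Karoui and Purdom (2018)). For logistic regression, Zhao and Cand\`es (2022) proposed to shrink the MLE before resampling, so that the Bootstrap sample has the right signal strength. They support the method by simulations, with elliptical covariates as the motivating case, and leave large coefficients for future research. We are not aware of a proof of SOC for any confidence procedure based on the logistic MLE with $p$ proportional to $n$.

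This paper gives such a proof, and goes on to every higher order. We assume
\begin{equation}\label{design}
x_i\sim N_p(0,\lambda_i^2\Sigma),
\end{equation}
where the positive definite matrix $\Sigma$ and the scales $\lambda_1,\dots,\lambda_n$ are unknown. Conditionally on the scales, this covers elliptical laws that are Gaussian scale mixtures. We construct a resized Bootstrap and a pivot for which the normal approximation has error $n^{-1/2+\epsilon}$, the Bootstrap has error $n^{-1+\epsilon}$, and the $k$-th iterate has coverage error $n^{-(k+1)/2+\epsilon}$. Thus any polynomial accuracy can be reached, although $\beta$ cannot be estimated consistently in norm and the model has of the order of $n^2$ nuisance parameters.

The classical proof of SOC expands the estimator around the true parameter, which is impossible here. We argue instead in three steps. By invariance, the law of the pivot depends only on a vector $\theta\in\R^{n+1}$, which can be estimated at the rate $n^{-1/2+\epsilon}$ in the supremum norm. Next, this law has derivatives of every order in $\theta$ that are $O(n^\epsilon)$ in the same norm. Finally, a small function with such derivatives has a small gradient, so each Bootstrap iteration gains a factor $n^{-1/2+\epsilon}$.

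Several ideas are borrowed. Resizing is due to Zhao and Cand\`es (2022), and Bootstrap iteration to Beran (1987) and Hall and Martin (1988). Differentiating along a smooth coupling of the model is the approach of Koltchinskii and Zhilova (2021) and Koltchinskii (2022) to bias reduction. The leave-one-out step follows El Karoui (2018). Lei, Bickel and El Karoui (2018) applied the second order Poincar\'e inequality to high dimensional M-estimators, and our integration by parts is the usual one of Malliavin calculus. The new ingredients are the control of all derivatives of the unpenalized MLE up to the existence threshold, and an explicit direction along which the corrected pivot is non-degenerate.

Section \ref{sec:boot} describes the method and Section \ref{sec:main} states the results. Section \ref{sec:proofs} contains the proofs, and Section \ref{sec:conc} concludes.

\section{Description of the Resized Bootstrap}\label{sec:boot}

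Define $\theta=(\gamma_1,\dots,\gamma_n,\rho)$ by
\[
\gamma_i=\lambda_i(\beta'\Sigma\beta)^{1/2},\qquad \rho=\frac{a'\beta}{\{(a'\Sigma^{-1}a)(\beta'\Sigma\beta)\}^{1/2}} .
\]
Here $\gamma_i$ is the standard deviation of $x_i'\beta$. Let $e_1,\dots,e_p$ be the standard basis, and let $\PP_\theta$ denote the model (\ref{model}) with
\begin{equation}\label{canon}
x_i\sim N_p(0,\gamma_i^2I_p),\qquad \beta=e_1,\qquad a=e(\rho):=\rho e_1+(1-\rho^2)^{1/2}e_2 .
\end{equation}
A linear change of the covariates and a rescaling of $a$ bring any model (\ref{model})--(\ref{design}) with $\beta\ne0$ to this form. The statistics $\hth$, $R_n$ and $T_n$ below are invariant under these changes. Their joint law therefore depends only on $\theta$.

We treat two cases. In case (G) the scales are known to be equal. In case (E) they are unknown.

\paragraph{Estimating $\theta$.}
Let $\kappa=p/n$. Let $U_\gamma$ have the density $f_\gamma(t)=2\phi(t)\sigma(\gamma t)$, and put $\nu(\gamma)=\E U_\gamma$. The function $\nu$ is smooth, with $\nu(0)=0$ and $\nu'>0$. Define
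\[
S=n^{-1}\sum_iZ_iZ_i',\qquad \bar Z=n^{-1}\sum_iZ_i,\qquad Q=\bar Z'S^{-1}\bar Z,\qquad \hat\tau=(a'S^{-1}a)^{1/2}.
\]
Put $h_i=\kappa$ in case (G), and let $h_i=n^{-1}Z_i'S^{-1}Z_i$ be the $i$-th leverage in case (E). With $r_i=[h_i/\{\kappa(1-h_i)\}]^{1/2}$, let $\hat g$ solve
\begin{equation}\label{pilot}
n^{-1}\sum_i(1-h_i)\,r_i\,\nu(\hat g r_i)=(Q-\kappa)^{1/2}.
\end{equation}
The estimator $\hth$ has the coordinates
\[
\hat\gamma_i=\hat g r_i,\qquad \hat\rho=\frac{a'S^{-1}\bar Z}{\hat\tau(Q-\kappa)^{1/2}} .
\]
Least squares has been used in this way for Gaussian designs since Brillinger (1983); see Chen, Liu and Mukherjee (2024) for proportional dimension. That quadratic forms such as $r_i^2$ recover the scales is familiar from Couillet, Pascal and Silverstein (2015). A Bootstrap sample is a sample from $\PP_*=\PP_{\hth}$. Both covariates and responses are resampled, whereas Zhao and Cand\`es (2022) keep the covariates fixed.

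\paragraph{The pivot.}
Define the inflation factor $\alpha(\theta)=\E_\theta[\hb_1\,I(\hb\text{ exists},\ \|\hb\|\le\log n)]$. It does not depend on $\rho$. Put
\[
\hat\psi=\frac{a'\hb}{\alpha(\hth)},\qquad R_n=\frac{\sqrt n(\hat\psi-\psi)}{\hat\tau},\qquad T_n=\frac{R_n-m(\hth)}{s(\hth)},
\]
where
\[
m(\theta)=\E_\theta[R_nI(|R_n|\le n)],\qquad s^2(\theta)=\E_\theta[\{R_n-m(\theta)\}^2I(|R_n|\le n)].
\]
Whenever one of these statistics is undefined we give it a fixed default value, and we do the same if $\hth\notin(0,\infty)^n\times(-1,1)$. These events will have negligible probability.

\paragraph{Confidence bounds.}
Fix a level $u\in(0,1)$ and let $z_u=\Phi^{-1}(u)$. Define $t_0(\theta)=z_u$ and
\begin{equation}\label{iterate}
t_{k+1}(\theta)=t_k(\theta)+\big\{\text{the $u$-quantile of }T_n-t_k(\hth)\text{ under }\PP_\theta\big\}.
\end{equation}
The lower confidence bound of order $k$ is
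\[
L_k(u)=\hat\psi-n^{-1/2}\hat\tau\{m(\hth)+s(\hth)t_k(\hth)\}.
\]
So $L_0$ uses the normal quantile, $L_1$ is the percentile-$t$ Bootstrap bound, and $L_k$ is its iterate. As usual, Bootstrap expectations are taken to be exact and Monte Carlo error is ignored. In case (G) the functions $\alpha,m,s,t_k$ have at most two arguments, so they can be tabulated one after another. In case (E) they require nested simulation.

\section{Main Results}\label{sec:main}

With $N$ a standard normal variable independent of the $U_{\gamma_i}$, put
\[
\kappa_*(\theta)=\min_{t\in\R}\ n^{-1}\sum_i\E(N-tU_{\gamma_i})_+^2\ \le\ 1/2 .
\]
For equal scales this is the threshold of Cand\`es and Sur (2020): if $p/n$ stays above it by a fixed amount, then the MLE fails to exist with probability tending to one. Fix $\delta\in(0,1/2)$ and assume the following.
\begin{enumerate}[label=(C.\arabic*)]
\item $\delta\le\gamma_i\le1/\delta$ for all $i$, and $|\rho|\le1-\delta$.
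\item $p\ge2$ and $p/n\le\kappa_*(\theta)-\delta$.
\item In case (G), $\lambda_1=\dots=\lambda_n$. In case (E), $p\ge\delta n$.
\end{enumerate}
The procedure does not use $\delta$. In the theorems $\epsilon>0$ and $A>0$ are arbitrary. All bounds hold for large $n$, uniformly over all $(p,a,\beta,\Sigma,\lambda_1,\dots,\lambda_n)$ satisfying (C.1)--(C.3), with constants depending only on $\delta,\epsilon,A$ and $k$.

\subsection{Rate of Normal Approximation}

\begin{theorem}\label{thm:normal}
Suppose (C.1)--(C.3) hold. Then
\begin{enumerate}[label=\emph{(\alph*)}]
\item $\PP(\|\hth-\theta\|_\infty>n^{-1/2+\epsilon})=O(n^{-A})$, and $\alpha(\theta)$ and $s(\theta)$ lie between two positive constants;
\item $\sup_x|\PP(T_n\le x)-\Phi(x)|=O(n^{-1/2+\epsilon})$.
\end{enumerate}
\end{theorem}

This already gives valid intervals for contrasts that carry a fixed fraction of the signal, and for covariates with unknown unequal scales.

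\subsection{Rate of Bootstrap Approximation}

Let $T_n^*$ be the pivot computed from a Bootstrap sample, in which the true value of the contrast is $\hat\rho$.

\begin{theorem}\label{thm:soc}
Suppose (C.1)--(C.3) hold. Then with probability $1-O(n^{-A})$,
\[
\sup_x\big|\PP_*(T_n^*\le x)-\PP(T_n\le x)\big|\le n^{-1+\epsilon}.
\]
\end{theorem}

Thus the Bootstrap is second order correct. The next theorem is our main result.

\begin{theorem}\label{thm:all}
Suppose (C.1)--(C.3) hold. Then for every integer $k\ge0$, uniformly in $u\in[\delta,1-\delta]$,
\[
\PP\big(L_k(u)\le\psi\big)=u+O\big(n^{-(k+1)/2+\epsilon}\big).
\]
Moreover, $|L_k(u)-L_0(u)|\le\hat\tau n^{-1+\epsilon}$ with probability $1-O(n^{-A})$.
\end{theorem}

For $u>1/2$, the interval $[L_k(u),L_k(1-u)]$ therefore has coverage $2u-1+O(n^{-(k+1)/2+\epsilon})$. Its length is $2z_us(\theta)\hat\tau n^{-1/2}\{1+O_p(n^{-1/2+\epsilon})\}$, so iteration has no first order cost in length.

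\begin{remark}
Consider case (G) with $\lambda_i=1$, a fixed signal strength, $p/n\to\kappa_0>0$ and $\rho=O(n^{-1/2})$. Let $\alpha_\star,\sigma_\star$ be the constants of Zhao, Sur and Cand\`es (2022). Their Lemma 3.1 and Theorem 3.1 give $\alpha(\theta)\to\alpha_\star$ and $R_n\Rightarrow N(0,(1-\kappa_0)\sigma_\star^2/\alpha_\star^2)$, because $\hat\tau^2/(a'\Sigma^{-1}a)\to(1-\kappa_0)^{-1}$ in probability. By Theorem \ref{thm:normal}, our interval then agrees to first order with their interval, which uses the true $\Sigma$ and the true signal strength.
\end{remark}

\begin{remark}
The bounds are uniform in the scales. If the scales are random, the theorems hold conditionally on any realization satisfying (C.1)--(C.3), and their distribution need not be modelled.
\end{remark}

\begin{remark}
The covariates here are random and continuous, and probabilities are not conditional on them. This is why no smoothing is needed, and why there is no conflict with the negative result of Das and Das (2020) for a fixed lattice design. Our theorems do not cover that setting.
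\end{remark}

\section{Proof of the Results}\label{sec:proofs}

\subsection{Notations}

We work under $\PP_\theta$, write $e=e(\rho)$, and let $Z$ be the matrix with rows $Z_i'$. Then $Z=\diag(\gamma_i)G$, where the rows $G_i$ are independent with densities $2\phi_p(g)\sigma(\gamma_ig_1)$. The first column $U$ of $G$ has entries with densities $f_{\gamma_i}$, and all other entries are independent standard normal. Each $G_i$ is also a standard normal vector multiplied by a random sign.

The norm $\|\cdot\|$ is the Euclidean or operator norm. The symbol $\nabla$ denotes differentiation in $G$, with increments of $G$ measured in the Frobenius norm. For $F\in\R^n$, $\bar F$ is the mean of its coordinates, and $\circ$ is the coordinatewise product. The letters $c,C$ denote positive constants.

\paragraph{Cubes and orders of magnitude.}
Let $\mathbb V=\R^{n+1}$ in case (E). In case (G), let $\mathbb V$ be the subspace in which the first $n$ coordinates are equal. Fix $\theta^\circ$ satisfying (C.1)--(C.3). A \emph{cube} is a set $\{\theta\in\mathbb V:\|\theta-\theta^\circ\|_\infty\le r\}$, with $r>0$ not depending on $n$ or $\theta^\circ$. The minimizing $t$ in $\kappa_*$ stays bounded, so $\kappa_*$ is Lipschitz in $\|\cdot\|_\infty$. We take $r$ so small that the conditions hold on the cube with $\delta/2$ in place of $\delta$. The radius will be reduced finitely many times. All estimates are uniform in $\theta^\circ$, in $\theta$ in the current cube, and in any index involved.

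We write $X\prec a_n$, or $X=O_\prec(a_n)$, if $\|X\|_{L^q}\le C_{q,\epsilon}n^\epsilon a_n$ for all $q\ge1$ and $\epsilon>0$. Such bounds can be multiplied, and they pass to maxima over polynomially many indices. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-A})$ for every $A$. We write $X\approx X'$ if, for every $A$, $|X-X'|\le n^{-A}$ w.o.p.

A deterministic function $f$ on a cube is \emph{regular} if, for every $j\ge0$, the norm of $D^jf$ as a multilinear form on $(\mathbb V,\|\cdot\|_\infty)$ is $\prec1$. We shall often use the following fact:
\begin{equation}\label{interp}
f\text{ regular},\ f\prec n^{-B}\quad\Longrightarrow\quad\|D^jf\|\prec n^{-B}\text{ on a smaller cube, for every }j.
\end{equation}
Indeed, along a line, Taylor's formula gives $|f^{(j)}(0)|\le C(t^{-j}\sup|f|+t^{M-j}\sup|f^{(M)}|)$ for small $t$ and $M>j$. Take $t=n^{-\epsilon}$ and $M$ large, and polarize.

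\paragraph{Smooth versions.}
The quantities of Section \ref{sec:boot} are called \emph{exact}. We analyse smooth versions of them, denoted by the same symbols, and compare the two at the end. Let $\zeta=e^{-\sqrt n}$. From now on $S=Z'Z/n+\zeta I$, and $\hb$ minimizes
\[
\cL(t)=n^{-1}\sum_i\ell(Z_i't)+\zeta\|t\|^2/2 .
\]
Put $\eta=Z\hb$, $d=\ell''(\eta)$ and $H=Z'\diag(d)Z/n+\zeta I$. For fixed $n$, these quantities are smooth in $(\theta,G)$, with derivatives of polynomial growth in $G$. This justifies all differentiations under the expectation below.

\paragraph{Three differential operators.}
Define
\[
v(\gamma,t)=\frac1{\phi(t)\sigma(\gamma t)}\int_t^\infty w\,\phi(w)\,\sigma'(\gamma w)\,dw .
\]
For $b=(b_1,\dots,b_n,b_0)\in\mathbb V$ with $\|b\|_\infty\le1$, put
\[
\cT_b=b_0\partial_\rho+\sum_ib_i\{\partial_{\gamma_i}+v(\gamma_i,U_i)\partial_{U_i}\},\qquad
\cD_1=\sum_i\gamma_i^{-1}e'\nabla_{G_i},\qquad
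\cD_2=\sum_i(e'G_i)\,e'\nabla_{G_i}.
\]
The first operator moves the data along with the parameter. The other two shift and rescale the covariates in the direction of the contrast: $\cD_1Z=\one e'$ and $\cD_2Z=Zee'$. A \emph{word} is a finite product of these operators, possibly empty and possibly with different $b$'s. Constants may depend on its length.

A \emph{row function} is a vector with coordinates $f_i(\gamma_i,\rho,G_{i1},G_{i2})$, where each derivative of $f_i$ is bounded by a polynomial in $(G_{i1},G_{i2})$, uniformly in $i$ and $n$. By Lemma \ref{lem:tools}(c) below and induction, every word $\cD$ satisfies
\begin{equation}\label{DZ}
\cD Z=\diag(F^0)Z+F^1e_1'+F^2e_2'
\end{equation}
with row functions $F^0,F^1,F^2$, of which $F^0$ is deterministic.

A smooth scalar $X(\theta,G)$ is \emph{tame} if $\cD X\prec1$ and $\|\nabla\cD X\|\prec n^{-1/2}$ for every word $\cD$. It is \emph{flat} if in addition $\|\nabla^2X\|\prec n^{-1}$ and $\max_i|\partial X/\partial U_i|\prec n^{-1}$.

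\subsection{Auxiliary Lemmas}

\begin{lemma}\label{lem:tools}
Let $X(\theta,G)$ be smooth, with derivatives of polynomial growth in $G$.
\begin{enumerate}[label=\emph{(\alph*)}]
\item $\|X-\E X\|_{L^q}\le C_q\big\|\,\|\nabla X\|\,\big\|_{L^q}$.
\item If $X$ is flat and $n\Var X\ge c$, then $\sup_x|\PP(X-\E X\le x\sqrt{\Var X})-\Phi(x)|\prec n^{-1/2}$.
\item We have $0\le v\le1$, the derivatives of $v$ grow at most polynomially in $t$, and $D(\E X)[b]=\E\cT_bX$.
\item For $j=1,2$ there is a row function $\xi^j$ with centered coordinates such that $\E\cD_jX=\E[X\sum_i\xi^j_i]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $U_i=\pi_{\gamma_i}(N_i)$, with $N_i$ standard normal and $\pi_\gamma$ increasing. Since $f_\gamma/\phi$ is log-concave, $0<\pi_\gamma'\le1$ (Caffarelli (2000)). Differentiating $\pi_\gamma'f_\gamma(\pi_\gamma)=\phi$ then gives $|\pi_\gamma''(t)|\le C(1+|t|)$. Part (a) is now the corresponding inequality for Gaussian vectors (Pisier (1986)).

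For a function $W$ of a standard Gaussian vector, Theorem 2.2 of Chatterjee (2009) bounds the total variation distance to the normal law with the same mean and variance by
\[
2\sqrt5\,(\E\|\nabla W\|^4)^{1/4}(\E\|\nabla^2W\|^4)^{1/4}/\Var W .
\]
Apply this to $W=\sqrt nX$ in the Gaussian coordinates. The gradient is $\prec1$. The Hessian has norm at most $\sqrt n\{\|\nabla^2X\|+\max_i|\pi_{\gamma_i}''(N_i)\,\partial X/\partial U_i|\}\prec n^{-1/2}$. This proves (b).

The integrand in $v$ is odd, so
\[
v(\gamma,t)=\int_0^\infty(w+|t|)\,e^{-|t|w-w^2/2}\,\frac{\sigma'(\gamma(w+|t|))}{\sigma(\gamma t)}\,dw .
\]
The fraction is at most $1$, which gives $0\le v\le1$. The bounds on the derivatives follow on each half-line from $|\sigma^{(j)}|\le C_j\sigma'$ for $j\ge1$ and $|(1/\sigma)^{(j)}|\le C_j/\sigma$. By construction $\partial_\gamma f_\gamma+\partial_t(vf_\gamma)=0$, and integration by parts completes (c).

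Part (d) is also integration by parts. If $\cD_j=\sum_iV_i'\nabla_{G_i}$ and $p_i$ is the density of $G_i$, then $\xi_i^j=-\operatorname{div}V_i-V_i'\nabla\log p_i$.
\end{proof}

In particular, if $X$ is tame, then $\E X$ is regular and $\cD X-\E\cD X\prec n^{-1/2}$ for every word $\cD$.

\begin{lemma}\label{lem:good}
There is an event $\cG$ with $\PP(\cG^c)\le Ce^{-cn}$ on which $\|Z\|\le C\sqrt n$ and the following bounds hold, also after any one term is deleted from the sums. For all $t$,
\[
n^{-1}\sum_i\ell(Z_i't)\ge c\|t\|,
\]
and for every $K$ and all $\|t\|\le K$,
\[
n^{-1}\sum_i\ell''(Z_i't)Z_iZ_i'\succeq c(K)I,\qquad n^{-1}\sum_i|\ell'(Z_i't)|\ge c(K).
\]
\end{lemma}

\begin{proof}
The bound on $\|Z\|$ is the usual one for Gaussian matrices. We show that, for a small $\delta_1>0$ and with the stated probability,
\begin{equation}\label{robust}
\|(G_Jt)_-\|\ge c\sqrt n\quad\text{for all unit $t$ and all sets $J$ of at least $(1-\delta_1)n$ rows.}
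\end{equation}

We use Gordon's inequality in the form of Thrampoulidis, Oymak and Hassibi (2015). For a standard Gaussian matrix $W$, independent standard Gaussian vectors $g,\tilde g$, a continuous function $\Psi$, and $w,l$ ranging over compact sets,
\[
\PP\big(\min_w\max_l\{l'Ww+\Psi(w,l)\}<x\big)\le2\PP\big(\min_w\max_l\{\|w\|g'l+\|l\|\tilde g'w+\Psi(w,l)\}\le x\big).
\]
Fix $J$ and write $G_J=(U_J,-W)$ and $t=(t_1,w)$, where $r=\|w\|\le1$ and $t_1=\pm(1-r^2)^{1/2}$. Then $\|(G_Jt)_-\|\ge\max_l\{l'Ww-t_1l'U_J\}$, where $l$ ranges over the nonnegative unit vectors. Apply the inequality conditionally on $U$, once for each sign of $t_1$. It remains to bound $\|(rg-t_1U_J)_+\|-r\|\tilde g\|$ from below.

Put $\omega^2=n^{-1}\sum_{i=1}^n\E(rN-t_1U_i)_+^2$. On the half circle of pairs $(t_1,r)$ we have $\omega\ge c$ by compactness, and $\omega^2\ge r^2\kappa_*\ge r^2(\kappa+\delta/2)$. Hence $\omega-r\sqrt\kappa\ge c_1>0$. Deleting $\delta_1n$ terms changes $\omega^2$ by at most $C\delta_1$. Now use Bernstein's inequality on a finite net of the half circle, and concentration of $\|g\|$, $\|U\|$ and $\|\tilde g\|$. For small $\delta_1$ this gives
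\[
\min_{t_1,r}\big\{\|(rg-t_1U_J)_+\|-r\|\tilde g\|\big\}\ge c_1\sqrt n/2
\]
outside an event of probability $Ce^{-c_2n}$, where $c_2$ does not depend on $\delta_1$. For small $\delta_1$ there are at most $e^{c_2n/2}$ sets $J$, and (\ref{robust}) follows.

Given a unit vector $t$, delete the $\lfloor\delta_1n\rfloor$ rows with the largest values of $(G_i't)_-$. By (\ref{robust}) some remaining value is at least $c$, and hence so is every deleted one. Since $\ell(x)\ge x_-$, this proves the first bound. If $\|t\|\le K$, then at most $\delta_1n/2$ indices have $|Z_i't|>C(K)$. On the other indices $\ell''$ and $|\ell'|$ are bounded below. These indices satisfy $\sum Z_iZ_i'\succeq cnI$ by (\ref{robust}). This proves the other two bounds.
\end{proof}

As $\cL(0)=\log2$, on $\cG$ the quantities $\|\hb\|$, $\|H^{-1}\|$ and $\|S^{-1}\|$ are at most $C$. The same holds for their versions with one row deleted. Also on $\cG$, the exact MLE exists and is within $C\zeta$ of $\hb$, and the exact $S^{-1}$ is within $C\zeta$ of the smooth one. Off $\cG$ the three norms are at most $C/\zeta$. Since $\zeta^{-q}\PP(\cG^c)\to0$ for every $q$, all their moments are bounded. In the same way, we may ignore $\cG^c$ when bounding any quantity that is at most a polynomial in $n$, $\|G\|$ and $1/\zeta$.

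\begin{lemma}\label{lem:loo}
Let $\hb^{[i]}$ minimize $\cL$ with the $i$-th term deleted. Then
\[
\|\hb-\hb^{[i]}\|\prec n^{-1/2},\qquad\max_{j\ne i}|Z_j'(\hb-\hb^{[i]})|\prec n^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $H^{[i]}$ be the Hessian of the reduced objective at $\hb^{[i]}$, and put $w=(H^{[i]})^{-1}Z_i/n$. Then $\|w\|\prec n^{-1/2}$. For $j\ne i$, conditioning on all rows other than the $i$-th gives $Z_j'w\prec n^{-1/2}$. Choose $t\in(0,1)$ with $t=-\ell'(Z_i'\hb^{[i]}+tZ_i'w)$, and put $\tilde\beta=\hb^{[i]}+tw$.

In the Taylor expansion of the gradient of $\cL$ at $\tilde\beta$, the linear term $tH^{[i]}w$ cancels the contribution $-tZ_i/n$ of the $i$-th observation. The gradient therefore has norm at most
\[
Cn^{-1}\|Z\|\sqrt n\,\max_{j\ne i}(Z_j'w)^2\prec n^{-1}.
\]
On $\cG$ both $\tilde\beta$ and $\hb$ are bounded, so Lemma \ref{lem:good} gives $\|\hb-\tilde\beta\|\prec n^{-1}$. Both claims follow.
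\end{proof}

\begin{lemma}\label{lem:tame}
\begin{enumerate}[label=\emph{(\alph*)}]
\item The variables $\hb_1$, $e'H^{-1}Z'd/n$, and $\bar F$ for a row function $F$, are tame.
\item The variables $e'\hb$, $Q$, $e'S^{-1}e$, $e'S^{-1}\bar Z$ and $h_1,\dots,h_n$ are flat. On $\cG$ their gradients have norm at most $Cn^{-1/2}$.
\item On $\cG$, $\|\cT_b\hb\|\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $B\in\R^p$ \emph{stable} if $\|B\|\prec1$, $\|\nabla B\|\prec n^{-1/2}$, and for each $i$ there is $B^{[i]}$, not depending on $G_i$, with $\|B-B^{[i]}\|\prec n^{-1/2}$. Call $F\in\R^n$ \emph{delocalized} if $\|F\|_\infty\prec1$, $\|\nabla F\|\prec1$, and for each $i$ there is $F^{[i]}$, not depending on $G_i$, with $\|F-F^{[i]}\|\prec1$. Row functions are delocalized.

For any first order differential operator $\partial$, the score equation gives
\begin{equation}\label{dbeta}
H\,\partial\hb=-n^{-1}\big\{(\partial Z)'\ell'(\eta)+Z'(d\circ(\partial Z)\hb)\big\}.
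\end{equation}
With Lemma \ref{lem:loo}, this shows that $\hb$ is stable. It also proves (c), since $\|\cT_bZ\|\le C\sqrt n$ on $\cG$. Both classes are closed under sums. We check four further rules, in which $k\in\{1,2\}$.

(i) \emph{If $B$ is stable, then $ZB$ and $(e_k'B)\one$ are delocalized.} We have $Z_i'B=Z_i'B^{[i]}+Z_i'(B-B^{[i]})\prec1$, by independence for the first term. For $(ZB)^{[i]}$ take $ZB^{[i]}$ with its $i$-th coordinate set to zero. The remaining bounds follow from $\|Z\|\prec\sqrt n$.

(ii) \emph{If $F$ is delocalized, then $Z'F/n$ and $\bar Fe_k$ are stable.} Take $(Z'F/n)^{[i]}=n^{-1}\sum_{j\ne i}Z_jF_j^{[i]}$. It differs from $Z'F/n$ by at most $n^{-1}(\|Z\|\,\|F-F^{[i]}\|+\|Z_i\|\,|F_i|)\prec n^{-1/2}$. The other bounds are immediate.

(iii) \emph{A smooth function with derivatives of polynomial growth, applied coordinatewise to finitely many delocalized vectors, gives a delocalized vector.} This follows from the mean value theorem.

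(iv) \emph{If $B$ is stable, then so are $H^{-1}B$ and $S^{-1}B$.} Put $Y=H^{-1}B$ and $Y^{[i]}=(H^{[i]})^{-1}B^{[i]}$. By Lemma \ref{lem:loo}, $H=H^{[i]}+d_iZ_iZ_i'/n+E_i$ with $\|E_i\|\prec n^{-1/2}$. Since $Z_i'Y^{[i]}\prec1$ by independence,
\[
\|Y-Y^{[i]}\|=\big\|H^{-1}\{B-B^{[i]}-E_iY^{[i]}-d_iZ_i(Z_i'Y^{[i]})/n\}\big\|\prec n^{-1/2}.
\]
As in (i), this yields $\|ZY\|_\infty\prec1$. Next,
\begin{equation}\label{dY}
H\,\partial Y=\partial B-n^{-1}\big\{(\partial Z)'(d\circ ZY)+Z'(d\circ(\partial Z)Y)+Z'(\partial d\circ ZY)\big\}.
\end{equation}
The vector $d=\ell''(Z\hb)$ is delocalized by (i) and (iii). Together with the bound on $\|ZY\|_\infty$, this gives $\|\nabla Y\|\prec n^{-1/2}$. For $S$, replace $d$ by $\one$.

Consider the smallest family of vectors that contains $\hb$ and the row functions, and is closed under sums and the operations (i)--(iv). Its members are stable or delocalized. By (\ref{DZ}), (\ref{dbeta}) and (\ref{dY}), each of $\cT_b,\cD_1,\cD_2$ maps the family into itself. Hence the first two coordinates of each of its $p$-vectors are tame. The family contains $e$ and $\bar Z$, and $Q$ is the mean of $ZS^{-1}\bar Z$. This proves (a), and the tameness of the variables in (b) other than the leverages.

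For the leverages, put
\[
P=ZS^{-1}Z'/n .
\]
By (\ref{DZ}), every word applied to $Z/\sqrt n$ gives a matrix with operator norm $\prec1$, whose derivative in $G$ is $\prec n^{-1/2}$ in the Frobenius norm. This property is preserved by products and by inverting $S$. So $P$ has it, and its diagonal entries are tame.

It remains to prove flatness. Put $B_1=S^{-1}e$ and $B_2=S^{-1}\bar Z$. The gradients with respect to $Z$ of $e'\hb$, $e'S^{-1}e$, $Q$ and $e'S^{-1}\bar Z$ are $n^{-1}$ times
\begin{gather*}
-\ell'(\eta)(H^{-1}e)'-(d\circ ZH^{-1}e)\hb',\qquad-2(ZB_1)B_1',\\
2(\one-ZB_2)B_2',\qquad(\one-ZB_2)B_1'-(ZB_1)B_2'.
\end{gather*}
Each is a sum of matrices $FB'$ with $F$ delocalized and $B$ stable. Such a matrix has entries $\prec1$, and its derivative is $\prec1$ in the Frobenius norm. This gives flatness.

For the leverages,
\begin{equation}\label{dP}
\partial P=n^{-1}(I-P)(\partial Z)S^{-1}Z'+\text{its transpose}.
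\end{equation}
Thus $\partial P_{jj}/\partial Z_{i1}=2n^{-1}(I-P)_{ji}(ZS^{-1}e_1)_j\prec n^{-1}$. A second differentiation of (\ref{dP}) gives $\|\nabla^2P_{jj}\|\prec n^{-1}$. The bounds on $\cG$ can be read from the same formulas.
\end{proof}

\begin{lemma}\label{lem:comp}
Let $X_1,\dots,X_M$ be uniformly tame, or uniformly flat, with $M\le n+3$. Suppose that $f$ and each of its derivatives, as a multilinear form on $(\R^M,\|\cdot\|_\infty)$, are uniformly $\prec1$. Then $f(X_1,\dots,X_M)$ is tame, or flat, respectively. Sums and products of two such variables have the same property.
\end{lemma}

\begin{proof}
By the chain rule, a word applied to $f(X)$ is a finite sum of terms $D^jf(X)[\cD^{(1)}X,\dots,\cD^{(j)}X]$. The bounds defining tameness and flatness pass to the maximum over the $M$ coordinates. A derivative in $G$ contributes one factor $\prec n^{-1/2}$. Two derivatives, or a derivative in $U_i$, contribute $\prec n^{-1}$ when the $X_l$ are flat and the word is empty. Products are handled by the Leibniz rule.
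\end{proof}

\begin{lemma}\label{lem:pilot}
There are smooth versions of $\hth$ and $\hat\tau$, each $\approx$ the exact one, with the following properties. The coordinates of $\hth$ and the variable $1/\hat\tau$ are flat, and on $\cG$ their gradients have norm at most $Cn^{-1/2}$. Moreover $c\le\hat\tau\le C$,
\[
\|\hth-\theta\|_\infty\prec n^{-1/2},\qquad\max_i|\cD_2\hat\gamma_i|\prec\zeta .
\]
\end{lemma}

\begin{proof}
We first study the exact statistics. Write $O^*(a_n)$ for a quantity that is at most $n^\epsilon a_n$ w.o.p., for every $\epsilon>0$. Let $Z^1,Z^2$ be the first two columns of $Z$, and let $\Pi$ be the projection onto the orthogonal complement of the other columns.

Changing the sign of one row of those columns shows that $\E\Pi$ is diagonal, say $\E\Pi=\diag(w_i)$. Here $\bar w=1-\kappa+2/n\ge1/2$. For fixed vectors $x,x_0$ we have
\begin{equation}\label{iso}
x'\Pi x_0=x'\diag(w_i)x_0+O^*(n^{-1/2}\|x\|\,\|x_0\|).
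\end{equation}
To see this, apply Lemma \ref{lem:tools}(a) and (\ref{dP}) to the version of $\Pi$ with ridge $\zeta$, which is within $C\zeta$ of $\Pi$ on $\cG$. Since $\Pi$ is independent of $Z^1$ and $Z^2$, (\ref{iso}) and moment bounds for independent sums give
\[
n^{-1}(\one,Z^1,Z^2)'\,\Pi\,(\one,Z^1,Z^2)=\begin{pmatrix}1-\kappa&\mu_1&0\\\mu_1&\mu_2&0\\0&0&\mu_2\end{pmatrix}+O^*(n^{-1/2}).
\]
Here $\mu_1=n^{-1}\sum_iw_i\gamma_i\nu(\gamma_i)$ and $\mu_2=n^{-1}\sum_iw_i\gamma_i^2$ lie in $[c,C]$. The formulas of partitioned regression now yield, each with error $O^*(n^{-1/2})$,
\begin{equation}\label{ols}
e'S^{-1}e=1/\mu_2,\qquad e'S^{-1}\bar Z=\rho\mu_1/\mu_2,\qquad Q-\kappa=\mu_1^2/\mu_2 .
\end{equation}
In particular $\hat\rho=\rho+O^*(n^{-1/2})$.

Next we claim that
\begin{equation}\label{lev}
1-h_i=w_i+O^*(n^{-1/2}),\qquad r_i^2=\gamma_i^2/\mu_2+O^*(n^{-1/2}).
\end{equation}
In case (G) this is clear, since all the $w_i$ are equal. In case (E), (\ref{iso}) shows that $(\Pi Z^1)_i$ and $(\Pi Z^2)_i$ are $O^*(1)$. Hence $1-h_i=\Pi_{ii}+O^*(n^{-1})$, which gives the first relation. Put $M=Z'Z$ and $M_i=M-Z_iZ_i'$. On $\cG$ we have $\|M_i^{-1}\|\le C/n$, and so $|\tr M_i^{-1}-\tr M^{-1}|\le C/n$. The Sherman--Morrison formula and concentration of Gaussian quadratic forms give
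\[
h_i/(1-h_i)=Z_i'M_i^{-1}Z_i=\gamma_i^2\tr M^{-1}+O^*(n^{-1/2}).
\]
Multiply by $1-h_i$ and average over $i$. This gives $\kappa=\mu_2\tr M^{-1}+O^*(n^{-1/2})$. As $\kappa\ge\delta$, the second relation follows.

By (\ref{ols}) and (\ref{lev}), the value $\sqrt{\mu_2}$ solves (\ref{pilot}) up to $O^*(n^{-1/2})$. The left side of (\ref{pilot}) is increasing in $\hat g$, with derivative at least $c$ near that value. So $\hat g=\sqrt{\mu_2}+O^*(n^{-1/2})$ and $\|\hth-\theta\|_\infty=O^*(n^{-1/2})$.

We have shown that w.o.p.\ the inputs $h_i$ (in case (E)), $Q-\kappa$, $e'S^{-1}e$ and $e'S^{-1}\bar Z$ lie in fixed compact intervals on which the defining formulas are smooth. Use their versions with ridge $\zeta$, and truncate each smoothly outside its interval. Also modify $\nu$ outside a large interval so that $c\le\nu'\le C$ and its higher derivatives are bounded. By the implicit function theorem, $\hth$ and $1/\hat\tau$ become bounded functions of the inputs, with derivatives of every order bounded in the supremum norm. Lemmas \ref{lem:tame} and \ref{lem:comp} give flatness and the gradient bounds. Boundedness turns $O^*$ into $\prec$.

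Finally, $\hat\gamma_i$ depends on the data only through $P$, since $Q=\one'P\one/n$. We have $(I-P)Z=\zeta ZS^{-1}$ and $\cD_2Z=Zee'$, so (\ref{dP}) gives $\|\cD_2P\|\prec\zeta$.
\end{proof}

If $f$ is regular on a cube of radius $r$, we define $f(\hth)$ by first truncating each coordinate of $\hth$ smoothly into that cube, leaving the cube of radius $r/2$ fixed. For $\theta$ in the cube of radius $r/4$, the truncation has no effect w.o.p. Lemmas \ref{lem:comp} and \ref{lem:pilot} then show that
\begin{equation}\label{plug}
f(\hth)\text{ is flat},\qquad f(\hth)-f(\theta)\prec n^{-1/2}\sup\|Df\| .
\end{equation}

\begin{lemma}\label{lem:alpha}
The smooth version $\alpha(\theta)=\E\hb_1$ is regular, with $c\le\alpha\le C$ and $\|D\alpha\|\le C$.
\end{lemma}

\begin{proof}
All claims except the lower bound follow from Lemmas \ref{lem:tools}(c), \ref{lem:good} and \ref{lem:tame}. Let $\hb^0$ minimize $\cL$ subject to $t_1=0$. It is independent of $U$, and bounded on $\cG$. The convex profile function $t_1\mapsto\min_{t_2,\dots,t_p}\cL(t)$ has derivative
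\[
n^{-1}\sum_i\gamma_iU_i\ell'(Z_i'\hb^0)=-n^{-1}\sum_i\gamma_i\nu(\gamma_i)|\ell'(Z_i'\hb^0)|+O_\prec(n^{-1/2})
\]
at zero. By Lemma \ref{lem:good} this is at most $-c$ w.o.p. The second derivative of the profile function is at most $C$ on $\cG$. Hence $\hb_1\ge c$ w.o.p.
\end{proof}

We now turn to variables on the scale of the pivot. Let $\cA$ be the class of smooth scalars $X$ such that every word in the operators $\cT_b$, $n^{-1/2}\cD_1$ and $n^{-1/2}\cD_2$, applied to $X$, is $\prec1$. This class contains the tame variables. It is closed under these operators, under sums and products, and under composition with smooth functions having bounded derivatives. If $X\in\cA$, then $\E X$ is regular. Furthermore,
\begin{equation}\label{scale}
X\text{ tame},\ X\prec n^{-1/2}\quad\Longrightarrow\quad\sqrt nX\in\cA .
\end{equation}
Indeed, a word containing a factor $n^{-1/2}\cD_j$ is controlled by tameness. For a word $\cD$ in the $\cT_b$ alone, $\cD X-\E\cD X\prec n^{-1/2}$. Also $\E\cD X$ is a derivative of $\E X$, and so is $\prec n^{-1/2}$ by (\ref{interp}).

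Define the smooth versions of $\hat\psi$ and $R_n$ from those of $\hb$, $\hth$, $\alpha$ and $\hat\tau$. Let $m=\E R_n$ and $s^2=\Var R_n$, and define $T_n$ from these.

\begin{lemma}\label{lem:root}
The variable $n^{-1/2}R_n$ is flat, $R_n$ and $T_n$ belong to $\cA$, the functions $m$ and $s$ are regular, and $c\le s\le C$. There is a bounded regular function $\bar\Omega(\theta)$ such that the operator
\[
\cW=n^{-1/2}(\cD_1+\bar\Omega\,\cD_2)
\]
satisfies $\cW T_n\ge c$ w.o.p. There is also $\Lambda\in\cA$ with $\E\cW X=\E[X\Lambda]$ for all $X$ as in Lemma \ref{lem:tools}.
\end{lemma}

\begin{proof}
Recall that $\psi=\rho$. By Lemma \ref{lem:tame} and (\ref{plug}), $n^{-1/2}R_n=(\hat\psi-\rho)/\hat\tau$ is flat. Changing the sign of the second column of $G$ shows that $\E\hb_2=0$, so $\E e'\hb=\rho\alpha(\theta)$. Concentration of $e'\hb$ and (\ref{plug}) give $\hat\psi-\rho\prec n^{-1/2}$. By (\ref{scale}), $R_n\in\cA$. Hence $m$ and $s^2$ are regular. On $\cG$ we have $\|\nabla R_n\|\le C$ by Lemmas \ref{lem:tame}, \ref{lem:pilot} and \ref{lem:alpha}. So $s\le C$ by Lemma \ref{lem:tools}(a).

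Put $\varpi=n^{-1}\sum_i|\ell'(\eta_i)|$. Formula (\ref{dbeta}) and the score equation $Z'\ell'(\eta)/n=-\zeta\hb$ give
\[
\cD_1(e'\hb)=\varpi\,e'H^{-1}e-(e'\hb)\,e'H^{-1}Z'd/n,\qquad\cD_2(e'\hb)=-(e'\hb)(1-2\zeta e'H^{-1}e).
\]
Since $\alpha$ does not depend on $\rho$, Lemma \ref{lem:pilot} gives $\cD_2\alpha(\hth)\prec\zeta$. Therefore
\[
\cD_1\hat\psi=\frac{\varpi\,e'H^{-1}e}{\alpha(\hth)}+\Omega\hat\psi,\qquad\cD_2\hat\psi=-\hat\psi+O_\prec(\zeta),
\]
where
\[
\Omega=-e'H^{-1}Z'd/n-\cD_1\alpha(\hth)/\alpha(\hth).
\]
The variable $\Omega$ is tame. It is bounded by $C$ on $\cG$, because $\cD_1$ is a derivative in a direction of norm at most $C\sqrt n$. Take $\bar\Omega=\E\Omega$. Then $\Omega-\bar\Omega\prec n^{-1/2}$, and the two terms proportional to $\hat\psi$ cancel up to this order. The derivative of $1/\hat\tau$ is multiplied by $\hat\psi-\rho\prec n^{-1/2}$. Thus
\[
\cW R_n=\frac{\varpi\,e'H^{-1}e}{\alpha(\hth)\hat\tau}+O_\prec(n^{-1/2}).
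\]
The main term is nonnegative, and at least $c$ on $\cG$.

By Lemma \ref{lem:tools}(d), the integration by parts formula holds with $\Lambda=n^{-1/2}\sum_i(\xi_i^1+\bar\Omega\xi_i^2)$. We have $\E\Lambda=0$ and $\E\Lambda^2\le C$, and $\Lambda\in\cA$ by (\ref{scale}). Hence $c\le\E\cW R_n=\E[R_n\Lambda]\le Cs$. So $s\ge c$, the functions $s$ and $1/s$ are regular, and $T_n\in\cA$. Finally, $\cW X\prec n^{-1/2}$ for every tame $X$. It follows that $\cW T_n=\cW R_n/s(\hth)+O_\prec(n^{-1/2})$, which is at least $c$ w.o.p.
\end{proof}

\begin{lemma}\label{lem:law}
Let $Y\in\cA$ satisfy $\cW Y\ge c_0$ w.o.p., for a constant $c_0>0$. Then there is a function $F(\theta,x)$, regular jointly in $\theta$ and $x\in\R$, such that for every $Y'\approx Y$ and every $A$,
\[
\sup_x|\PP_\theta(Y'\le x)-F(\theta,x)|=O(n^{-A}).
\]
\end{lemma}

\begin{proof}
Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,c_0/2]$ and to $1$ on $[c_0,\infty)$. Put
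\[
F(\theta,x)=\E_\theta[\chi(\cW Y)I(Y\le x)].
\]
First replace the indicator by $g(Y-x)$, where $g:\R\to[0,1]$ is smooth with bounded derivatives. By Lemma \ref{lem:tools}(c), any derivative in $x$ and in directions $b\in\mathbb V$ with $\|b\|_\infty\le1$ is a finite sum of terms $\E[Jg^{(l)}(Y-x)]$. Here $J\in\cA$ vanishes on $\{\cW Y<c_0/2\}$.

The variable $J_1=J/\cW Y$ also belongs to $\cA$ and vanishes on that set. For $l\ge1$,
\[
\E[Jg^{(l)}(Y-x)]=\E\big[J_1\,\cW\{g^{(l-1)}(Y-x)\}\big]=\E\big[(\Lambda J_1-\cW J_1)\,g^{(l-1)}(Y-x)\big].
\]
The new weight has the same two properties as $J$. After $l$ steps only $g$ itself remains. So every derivative is $\prec1$, uniformly in $x$, the directions and $g$. Let $g$ decrease to the indicator of $(-\infty,0]$. By the Arzel\`a--Ascoli theorem, $F$ is smooth with the same bounds.

Since $\chi(\cW Y)=1$ w.o.p., the claim holds for $Y'=Y$. It holds for every $Y'\approx Y$ because $\partial_xF\prec1$.
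\end{proof}

\subsection{Proof of Main Results}

We first compare the exact and smooth quantities. By the discussion after Lemma \ref{lem:good}, the exact $\alpha$ differs from the smooth one by $O(n^{-A})$ on the cube. We use the following observation repeatedly. If an exact function is within $O(n^{-A})$ of a regular function on a cube, then the two plug-in statistics are $\approx$ on a smaller cube. This holds because the two versions of $\hth$ are $\approx$ and lie in the first cube w.o.p.

Hence the two versions of $R_n$ are $\approx$. The exact $m$ and $s$ involve truncation at $n$, and the smooth $R_n$ is $\prec1$. So the two versions of $m$, and of $s$, differ by $O(n^{-A})$. Consequently the two versions of $T_n$ are $\approx$. The default values of Section \ref{sec:boot} are not used w.o.p. It suffices to prove the theorems at $\theta=\theta^\circ$, which lies in every cube.

\begin{proof}[Proof of Theorem \ref{thm:normal}]
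Part (a) follows from Lemmas \ref{lem:pilot}, \ref{lem:alpha} and \ref{lem:root}. For part (b), Lemma \ref{lem:tools}(b) applies to $n^{-1/2}R_n$ by Lemma \ref{lem:root}. So the Kolmogorov distance from $\{R_n-m(\theta)\}/s(\theta)$ to the standard normal law is $\prec n^{-1/2}$. By (\ref{plug}), this variable differs from $T_n$ by $O_\prec(n^{-1/2})$. Since $\Phi$ is Lipschitz, (b) follows, uniformly on a cube.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:soc}]
Let $F$ be the function that Lemma \ref{lem:law} associates with $Y=T_n$. For each $x$, the function $F(\theta,x)-\Phi(x)$ is regular in $\theta$. By Theorem \ref{thm:normal} it is $\prec n^{-1/2}$, uniformly in $x$. So (\ref{interp}) gives $\sup_x\|D_\theta F(\theta,x)\|\prec n^{-1/2}$. The exact $\hth$ lies in the cube and is within $n^{-1/2+\epsilon/2}$ of $\theta$ w.o.p. Therefore $\sup_x|F(\hth,x)-F(\theta,x)|\le n^{-1+\epsilon}/2$ w.o.p. By Lemma \ref{lem:law}, $F(\hth,\cdot)$ and $F(\theta,\cdot)$ are within $O(n^{-A})$ of the two distribution functions in the theorem.
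\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
We prove by induction on $k$ that, on some cube, the exact $t_k$ is within $O(n^{-A})$ of a regular function, again denoted by $t_k$, such that
\begin{equation}\label{hyp}
t_k-z_u\prec n^{-1/2},\qquad\PP_\theta(Y_k\le0)-u\prec n^{-(k+1)/2},\qquad\text{where }Y_k=T_n-t_k(\hth).
\end{equation}
For $k=0$ this is Theorem \ref{thm:normal}(b).

Assume it for $k$. Since $t_k(\hth)$ is tame, $Y_k\in\cA$ and $\cW Y_k=\cW T_n+O_\prec(n^{-1/2})\ge c$ w.o.p. Let $F_k$ be the function that Lemma \ref{lem:law} associates with $Y_k$. We have $Y_k=T_n-z_u+O_\prec(n^{-1/2})$, so
\[
\sup_x|F_k(\theta,x)-\Phi(x+z_u)|\prec n^{-1/2}.
\]
Interpolation in $x$, as in (\ref{interp}), shows that $\partial_xF_k\ge c$ for $|x|\le1$. Thus $F_k(\theta,\Delta_k(\theta))=u$ has a unique solution $\Delta_k(\theta)\in[-1,1]$. By implicit differentiation, $\Delta_k$ is regular.

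By Lemma \ref{lem:law} and the lower bound on the slope, $\Delta_k$ is within $O(n^{-A})$ of the exact quantile in (\ref{iterate}). So we may take $t_{k+1}=t_k+\Delta_k$. The same lower bound and (\ref{hyp}) give
\[
|\Delta_k(\theta)|\le C|F_k(\theta,0)-u|\prec n^{-(k+1)/2}.
\]
In particular $t_{k+1}-z_u\prec n^{-1/2}$.

Now (\ref{interp}) gives $\|D\Delta_k\|\prec n^{-(k+1)/2}$, and then (\ref{plug}) gives
\[
\Delta_k(\hth)-\Delta_k(\theta)\prec n^{-(k+2)/2}.
\]
On a smaller cube, $Y_{k+1}=Y_k-\Delta_k(\hth)$ w.o.p. Since $\partial_xF_k\prec1$, we obtain for every $\epsilon>0$
\[
\PP_\theta(Y_{k+1}\le0)=F_k(\theta,\Delta_k(\theta))+O(n^{-(k+2)/2+\epsilon})=u+O(n^{-(k+2)/2+\epsilon}).
\]
This completes the induction. All the estimates are uniform in $u\in[\delta,1-\delta]$.

Outside an event of negligible probability, $L_k(u)\le\psi$ holds exactly when the exact version of $Y_k$ is at most zero. So the coverage statement follows from (\ref{hyp}) and Lemma \ref{lem:law}. The last statement follows from $L_0(u)-L_k(u)=n^{-1/2}\hat\tau s(\hth)\{t_k(\hth)-z_u\}$ and the first bound in (\ref{hyp}).
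\end{proof}

\section{Conclusion}\label{sec:conc}

For logistic regression with Gaussian or scale mixture covariates, the Bootstrap keeps its classical advantage throughout the range of $p/n$ in which the MLE exists. The resized Bootstrap is second order correct, and each iteration gains a further factor $n^{-1/2+\epsilon}$. This holds with an unknown covariance matrix and, in proportional dimension, with an unknown scale for every observation.

The results have limits. The model has no intercept and the covariates are centered. With an intercept the number of successes enters the pivot as a lattice variable, and the operator $\cT_b$ would have to include jumps. Condition (C.1) excludes $\beta=0$, contrasts that carry all of the signal, and unbounded scales. We have not shown that the exponent $(k+1)/2$ is exact for a given $k$. Finally, the study is theoretical, and the finite sample behaviour and Monte Carlo cost of the iterates remain to be examined.

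\section*{References}
{\small
\begin{description}[leftmargin=1.5em,labelsep=0pt,itemsep=0pt]
\item Bellec, P. C. (2022). Observable adjustments in single-index models for regularized M-estimators. arXiv:2204.06990.
\item Beran, R. (1987). Prepivoting to reduce level error of confidence sets. \emph{Biometrika} \textbf{74}, 457--468.
\item Brillinger, D. R. (1983). A generalized linear model with ``Gaussian'' regressor variables. In \emph{A Festschrift for Erich L. Lehmann}. Wadsworth.
\item Caffarelli, L. A. (2000). Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} \textbf{214}, 547--563.
\item Cand\`es, E. J. and Sur, P. (2020). The phase transition for the existence of the maximum likelihood estimate in high-dimensional logistic regression. \emph{Ann. Statist.} \textbf{48}, 27--42.
\item Chatterjee, S. (2009). Fluctuations of eigenvalues and second order Poincar\'e inequalities. \emph{Probab. Theory Related Fields} \textbf{143}, 1--40.
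\item Chen, X., Liu, L. and Mukherjee, R. (2024). Method-of-moments inference for GLMs and doubly robust functionals under proportional asymptotics. arXiv preprint.
\item Choudhury, M. and Das, D. (2026). High dimensional Gaussian and Bootstrap approximations in generalized linear models. arXiv:2601.09925.
\item Couillet, R., Pascal, F. and Silverstein, J. W. (2015). The random matrix regime of Maronna's M-estimator with elliptically distributed samples. \emph{J. Multivariate Anal.} \textbf{139}, 56--78.
\item Das, D. and Das, P. (2020). On second order correctness of Bootstrap in logistic regression. arXiv preprint.
\item El Karoui, N. (2018). On the impact of predictor geometry on the performance on high-dimensional ridge-regularized generalized robust regression estimators. \emph{Probab. Theory Related Fields} \textbf{170}, 95--175.
\item El Karoui, N. and Purdom, E. (2018). Can we trust the bootstrap in high-dimensions? The case of linear models. \emph{J. Mach. Learn. Res.} \textbf{19}.
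\item Hall, P. (1992). \emph{The Bootstrap and Edgeworth Expansion}. Springer.
\item Hall, P. and Martin, M. A. (1988). On bootstrap resampling and iteration. \emph{Biometrika} \textbf{75}, 661--671.
\item Horowitz, J. L. and Rafi, A. (2023). Bootstrap based asymptotic refinements for high-dimensional nonlinear models. arXiv:2303.09680.
\item Koltchinskii, V. (2022). Estimation of smooth functionals in high-dimensional models: bootstrap chains and Gaussian approximation. \emph{Ann. Statist.} \textbf{50}.
\item Koltchinskii, V. and Zhilova, M. (2021). Estimation of smooth functionals in normal models: bias reduction and asymptotic efficiency. \emph{Ann. Statist.} \textbf{49}.
\item Lahiri, S. N. (1993). Bootstrapping the studentized sample mean of lattice variables. \emph{J. Multivariate Anal.} \textbf{45}, 247--256.
\item Lei, L., Bickel, P. J. and El Karoui, N. (2018). Asymptotics for high dimensional regression M-estimates: fixed design results. \emph{Probab. Theory Related Fields} \textbf{172}.
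\item Louart, C. (2026). A central limit theorem for regularized M-estimators. arXiv:2608.15034.
\item Maleki, A., Sen, S., Balakrishnan, S. et al. (2026). High-dimensional statistics: reflections on progress and open problems. arXiv:2605.05076.
\item Pisier, G. (1986). Probabilistic methods in the geometry of Banach spaces. \emph{Lecture Notes in Math.} \textbf{1206}, 167--241.
\item Sur, P. and Cand\`es, E. J. (2019). A modern maximum-likelihood theory for high-dimensional logistic regression. \emph{Proc. Natl. Acad. Sci. USA} \textbf{116}, 14516--14525.
\item Thrampoulidis, C., Oymak, S. and Hassibi, B. (2015). Regularized linear regression: a precise analysis of the estimation error. \emph{Proc. 28th Conference on Learning Theory}.
\item Yadlowsky, S., Yun, T., McLean, C. and D'Amour, A. (2021). SLOE: a faster method for statistical inference in high-dimensional logistic regression. \emph{Adv. Neural Inf. Process. Syst.} \textbf{34}.
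\item Zhao, Q. and Cand\`es, E. J. (2022). An adaptively resized parametric bootstrap for inference in high-dimensional generalized linear models. arXiv:2208.08944.
\item Zhao, Q., Sur, P. and Cand\`es, E. J. (2022). The asymptotic distribution of the MLE in high-dimensional logistic models: arbitrary covariance. \emph{Bernoulli} \textbf{28}.
\end{description}}

\end{document}
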